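\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\title[Systoles of congruence surfaces]{The optimal growth of systoles and kissing numbers\\ of congruence surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\sys}{\mathrm{sys}}
\newcommand{\Kiss}{\mathrm{Kiss}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nr}{\operatorname{nr}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}

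\begin{document}

\begin{abstract} We prove that a closed congruence arithmetic surface of genus $g$ has systole at most $(\frac43+o(1))\log g$ and at most $g^{4/3+o(1)}$ systoles, provided that its trace field has degree $o(\log g)$. The field, the quaternion algebra and the level structure are otherwise arbitrary. Both bounds are optimal, and they are the growth rates conjectured by Schmutz Schaller. For congruence hyperbolic $3$-manifolds we obtain the optimal constant $\frac23$.
\end{abstract}

\maketitle

\section{Introduction}

The systole $\sys(X)$ of a closed hyperbolic surface $X$ is the least length of a closed geodesic on $X$. The kissing number $\Kiss(X)$ counts the closed geodesics of that length. In terms of the genus $g$ of $X$,
\[\sys(X)\leq 2\log(4g-2)\;\;\text{and}\;\;\Kiss(X)\leq Cg^2/\log g.\]
The first bound compares the area of an embedded disk with that of $X$, and the second is due to Parlier \cite{Par}. See \cite{FBP} for refinements of the same order of growth.

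In the other direction, Buser and Sarnak \cite{BS} found arithmetic surfaces whose principal congruence covers have systole at least $\frac43\log g-C$. Katz, Schaps and Vishne \cite{KSV} extended this to all arithmetic surfaces and, with $\frac23\log(\vol)$ in place of $\frac43\log g$, to arithmetic $3$-manifolds. Schmutz Schaller \cite{Sch1} showed that principal congruence covers can have $g^{4/3-\varepsilon}$ systoles. Combinatorial and random methods give more flexible surfaces with smaller constants. Petri \cite{Pet} obtains $\frac47$ with systoles that form a pants decomposition, Petri and Walker \cite{PW} obtain $1$, and Cai \cite{Cai}, improving on \cite{LP}, obtains $1$ in every large genus.

Schmutz Schaller \cite{Sch2} conjectured that the arithmetic examples have the largest possible growth, that is, $\sys(X)\leq\frac43\log g+C$ and $\Kiss(X)\leq Cg^{4/3}$.\footnote{The preprint \cite{BM} announces the first inequality for all surfaces of large genus. We do not regard it as established. Its proof uses the bound $\lambda_k\leq\frac14+Ck/\mathrm{area}(X)$ for all $k$ (Theorem 2.2 there). This would give at least $\eta\cdot\mathrm{area}(X)/C-1$ Laplace eigenvalues below $\frac14+\eta$. However, when the systole tends to infinity, the number of these eigenvalues per unit area converges to a Plancherel mass, which is $O(\eta^{3/2})$.}

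The first place to look for better surfaces is among the other congruence groups, since one can vary the field, the quaternion algebra and the level structure. Makisumi \cite{Mak} proved that $\frac43$ cannot be improved along the \emph{principal} congruence covers of one \emph{fixed} congruence surface. The general case does not reduce to this one. A subgroup of level $N$ can have index far below $N^3$, and its set of traces need not have a simple description.

Our main results (Theorems \ref{thm_sys} and \ref{thm_kiss}) cover all of these groups. For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that every closed congruence surface $X$ of genus $g$, with invariant trace field of degree $n$, satisfies
\[\sys(X)\leq\Big(\frac43+\varepsilon\Big)\log g+C_\varepsilon n\;\;\text{and}\;\;\Kiss(X)\leq C_\varepsilon^n\, g^{4/3+\varepsilon}.\]
For $3$-manifolds, the first bound holds with $(\frac23+\varepsilon)\log\vol(X)$. The examples above show that all three constants are optimal. So among congruence surfaces with $n=o(\log g)$, both growth rates are the ones Schmutz Schaller predicted. The only congruence sequences that escape this conclusion are defined over fields of growing degree and bounded root discriminant, such as those in class field towers (Corollary \ref{cor_fields}). We prove nothing about non-congruence surfaces.

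The trace formula does not give these bounds directly, even under Selberg's eigenvalue conjecture: it counts geodesics of length at most $L$ with a main term of about $e^L$ and an error of about $ge^{L/2}$. We use additive Fourier analysis on the set of traces instead. The average of an additive character of the trace over any subgroup is bounded by the index of the subgroup times the norm of a convolution operator. For a character modulo $Q$, this norm is about $Q^{-3/2}$, once we discard the elements whose trace vanishes modulo a prime (Section \ref{sec_local}). That exponent is the source of $\frac43$. We then show that every subgroup keeps enough elements after this sieve (Section \ref{sec_sieve}) and that suitable local traces come from closed geodesics (Section \ref{sec_global}). Poisson summation produces a small trace (Section \ref{sec_sys}), and a second operator bound controls its multiplicity (Section \ref{sec_kiss}).

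The auxiliary prime in Section \ref{sec_global} plays the same role as in \cite{Mak}. Power-saving bounds for orbital integrals that are uniform over congruence lattices appear in work on limit multiplicities \cite{ABB,Fra}. What we need here is the exact exponent.

\section{Background}\label{sec_background}

We refer to \cite{MR,Voi} for quaternion algebras and arithmetic groups. Throughout, $X=\Gamma\backslash\mathbb H^r$ is a closed orientable arithmetic hyperbolic manifold of dimension $r\in\{2,3\}$. Its invariant trace field $K$ has degree $n$, ring of integers $\fo$ and absolute discriminant $D$. Its quaternion division algebra $B$ splits at one archimedean place $v_0$, which is real if $r=2$ and complex if $r=3$. The other archimedean places are real and ramify in $B$. We have $\Gamma\subset B^\times/K^\times$.

We write $\tr$ and $\nr$ for the reduced trace and norm. A superscript $1$ denotes the elements of norm one, and a hat denotes finite ad\`eles. Absolute values are normalized so that the product formula holds, and $q_\fp=\Nm\fp$. The symbol $\EE$ denotes an average for a Haar probability measure. The letter $C$ denotes positive constants, which are absolute unless we say otherwise.

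Let $\Gamma^1$ be the preimage of $\Gamma$ in $B^1$. We assume that $X$ is \emph{congruence}, which means that $\Gamma^1$ contains a principal congruence subgroup of the norm one group of an order in $B$. By strong approximation, $B^1$ is dense in $\widehat B^1$. Hence the closure $U$ of $\Gamma^1$ in $\widehat B^1$ is compact and open, and $\Gamma^1=U\cap B^1$.

Let $S\subset K^\times/K^{\times2}$ be the image of $\Gamma$ under $\nr$. It is a finite group, isomorphic to the quotient of $\Gamma$ by $\Gamma^1/\{\pm1\}$. We identify each class in $S$ with a fixed representative $d$, and we choose $\gamma_d\in B^\times$ of norm $d$ that represents an element of $\Gamma$. The element $\gamma_d$ normalizes $U$, and $d$ is positive at all real places.

For each prime $\fp$, the closure of $\Gamma$ in $B_\fp^\times/K_\fp^\times$ is compact. If $B_\fp$ is split, this closure fixes a vertex or the midpoint of an edge of the Bruhat--Tits tree. Let $\cO_\fp$ be the maximal order at that vertex, or at an end of that edge. If $B_\fp$ is a division algebra, let $\cO_\fp$ be its maximal order. In both cases:
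\begin{equation}\label{eq_adapted}
\text{each element of $\Gamma$ has a representative in $\cO_\fp$ whose norm has valuation $0$ or $1$.}
\end{equation}
In particular $U\subset\prod_\fp G_\fp$, where $G_\fp=\cO_\fp^1$.

Let $\Sigma$ be the finite set of primes that divide $2$, ramify in $B$ or satisfy $G_\fp\not\subset U$. Then
\[U=U_\Sigma\times\prod_{\fp\notin\Sigma}G_\fp\;\;\text{with}\;\;U_\Sigma\subset G_\Sigma=\prod_{\fp\in\Sigma}G_\fp.\]
For $\fp\notin\Sigma$, the group $G_\fp$ fixes no edge of the tree. So $\Gamma$ fixes the vertex $\cO_\fp$, and every $d\in S$ has even valuation at $\fp$.

Set $\kappa_\fp=q_\fp$ if $\fp$ ramifies in $B$, and $\kappa_\fp=1$ otherwise. Define
\[\iota=[G_\Sigma:U_\Sigma]\;\;\text{and}\;\;I=\iota\prod_\fp\kappa_\fp.\]
We write $a\preceq b$ if for each $\varepsilon>0$ we have $a\leq C_\varepsilon^n(DI)^\varepsilon b$, with $C_\varepsilon$ independent of $X$.

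Every ideal class of $K$ contains an ideal of norm at most $\sqrt D$. So, for $K$ as for any number field, the class number satisfies
\begin{equation}\label{eq_class}
h_K\leq \zeta_K(s)D^{s/2}\leq\zeta(s)^nD^{s/2}\quad(s>1).
\end{equation}

\begin{lem}\label{lem_size} The following hold.
\begin{itemize}
\item[(a)] $\prod_{\fp\in\Sigma}q_\fp\leq6^nI^4$, and $A^{|\Sigma|}\preceq1$ for every fixed $A\geq1$.
\item[(b)] $D^{3/2}I/|S|\preceq\vol(X)$ and $DI\leq C^n\vol(X)^3$.
\item[(c)] There is a prime $\fp_0\notin\Sigma$ with $\Nm\fp_0\preceq1$.
\end{itemize}
\end{lem}

\begin{proof} (a) Let $\fp\in\Sigma$ be split in $B$ and prime to $6$, and put $q=q_\fp$. The group $G_\fp=\SL_2(\fo_\fp)$ is perfect and is generated by its two elementary subgroups. On the permutation representation of a proper open subgroup, one of these acts non-trivially. So a non-trivial character of $\fo_\fp$ occurs, together with at least $(q-1)/2$ distinct conjugates under diagonal matrices. The trivial character also occurs. Hence proper open subgroups have index at least $(q+1)/2\geq\sqrt q$.

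Order $\Sigma$. Let $N_\fp$ be the projection to $G_\fp$ of the elements of $U_\Sigma$ that are trivial at all earlier primes. Define $N'_\fp$ in the same way using later primes. Then
\[\iota=\prod_{\fp\in\Sigma}[G_\fp:N_\fp]=\prod_{\fp\in\Sigma}[G_\fp:N'_\fp]\;\;\text{and}\;\;[N_\fp,N'_\fp]\subset U\cap G_\fp.\]
For $\fp$ as above, $G_\fp\not\subset U$, so $N_\fp$ or $N'_\fp$ is proper. The product of the norms of these primes is therefore at most $\iota^4$. The other primes in $\Sigma$ contribute at most $6^n\prod\kappa_\fp$, which proves the first claim. For the second, at most $nA^{4/\varepsilon}$ primes have norm below $A^{4/\varepsilon}$, and all others satisfy $A\leq q_\fp^{\varepsilon/4}$.

(b) The volume formula \cite[Chapter 11]{MR} and strong approximation give
\[\vol(X)=c_r\,\frac{D^{3/2}\zeta_K(2)}{(4\pi^2)^n}\cdot\frac{\iota}{|S|}\prod_{\fp\text{ ramified in }B}(q_\fp-1),\]
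where $c_2=8\pi$ and $c_3=4\pi^2$. Together with (a), this proves the first claim. Elements of $S$ have even valuation outside $\Sigma$, so the unit theorem gives $|S|\leq2^{n+|\Sigma|}h_K$. By \eqref{eq_class} with $s=2$, we get $|S|\preceq D$. Thus $D^{1/2}I\preceq\vol(X)$, and taking $\varepsilon=1/6$ proves the second claim.

(c) Let $p_0$ be the least rational prime that lies below a prime $\fp_0\notin\Sigma$. A prime $\fp$ with ramification index $e_\fp$ over $\mathbb Q$ divides the different at least $e_\fp-1$ times. Hence
\[\Big(\prod_{p<p_0}p\Big)^n\leq D\prod_{\fp\in\Sigma}q_\fp\leq6^nDI^4.\]
Chebyshev's estimate gives $p_0\leq C_\varepsilon(\prod_{p<p_0}p)^\varepsilon$, and $\Nm\fp_0\leq p_0^n$.
\end{proof}

\section{Oscillation of the trace}\label{sec_local}

In this section we fix a prime $\fp$ and drop it from the notation, so $\fo$ is now the local ring. Let $\pi$ be a uniformizer and let $P$ be the Jacobson radical of $\cO$. Then $P^e=\pi\cO$, where $e=1$ in the split case and $e=2$ in the ramified case. The quotient $\cO/P$ is $M_2(\FF_q)$ or $\FF_{q^2}$ respectively. We have $\tr(P^j)=\fp^{\lceil j/e\rceil}$, and the dual of $\cO$ for the trace form is $P^{1-e}$.

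Put $G_j=G\cap(1+P^j)$. For $i\geq1$, the index of $G_{ei}$ is $q^{3i}(1-q^{-2})$ in the split case and $q^{3i}(1+q^{-1})$ in the ramified case. In the latter case $G/G_1$ is the group of norm one elements of $\FF_{q^2}$. So, with $\vol(G)=1$,
\begin{equation}\label{eq_vol}
\vol(G_{ei})\leq2q^{-3i}\;\;\text{and}\;\;\vol(G_1)\leq2\kappa^2q^{-3}.
\end{equation}

For a function $F$ on $G$, let $\|F\|$ be the norm of the operator on $L^2(G)$ with kernel $F(x^{-1}y)$. Composing this operator with its adjoint gives
\begin{equation}\label{eq_TT}
\|F\|^2\leq\int_G|\Phi_F(x)|\,dx,\;\;\text{where}\;\;\Phi_F(x)=\int_GF(x^{-1}y)\overline{F(y)}\,dy.
\end{equation}
The \emph{level} of an additive character $\psi$ of $\fo$ is the least $k\geq0$ with $\psi(\fp^k)=1$.

We need a weight that removes the places where the phase $\tr(x^{-1}y)$ degenerates. If $\fp$ is odd, let $w$ be the indicator function of $\{x\in G:\tr x\notin\fp\}$. If $\fp$ divides $2$, let $w$ be the indicator function of $\pm H$, where $H=G\cap(1+8\cO)$. In both cases $w(-x)=w(x)$ and $\|w\|\leq1$.

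\begin{lem}\label{lem_osc} Let $\psi$ have level $k\geq1$. Then $w\cdot(\psi\circ\tr)=c+F$, where $c$ is a constant with $|c|\leq C/q$, which is zero unless $k=1$, and
\[\|F\|\leq C\,|2|^{-9}\,\kappa\, q^{-3k/2}.\]
\end{lem}

\begin{proof} There are three cases. The last two are $\fp$-adic versions of H\"ormander's argument for non-degenerate oscillatory integral operators.

\emph{Case 1: $\fp$ is odd and $k=1$.} Let $E$ be $\FF_q^\times$ or the group of norm one elements of $\FF_{q^2}$. For every character $\vartheta$ of $E$,
\begin{equation}\label{eq_weil}
\Big|\sum_{u\in E}\vartheta(u)\psi(u+u^{-1})\Big|\leq2\sqrt q,
\end{equation}
by \cite{Wei} and \cite{Li} respectively. In the ramified case take $c=0$. The non-zero eigenvalues of $F$ are such sums, with at most two terms removed, divided by $q+1$. So $\|F\|\leq Cq^{-1/2}=C\kappa q^{-3/2}$.

In the split case, $f=w\cdot(\psi\circ\tr)$ is a function on $\SL_2(\FF_q)$ that is invariant under conjugation by $\GL_2(\FF_q)$. Its eigenvalues are
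\[\frac1{(q^3-q)\chi(1)}\sum_{x\in\SL_2(\FF_q)}f(x)\chi(x),\]
where $\chi$ runs over the irreducible characters of $\GL_2(\FF_q)$. If $\chi(1)=1$, we get the mean $c$ of $f$. Each trace is taken $q^2+O(q)$ times, so $|c|\leq C/q$. Subtracting $c$ from $f$ removes this eigenvalue and leaves the others unchanged.

For the other characters we use the character table. We have $q-1\leq\chi(1)\leq q+1$, and $|\chi|\leq1$ on the $2(q^2-1)$ non-semisimple elements. The elements with eigenvalues $u^{\pm1}\in E\setminus\{\pm1\}$ form a class of size $q(q\pm1)$. On these classes $\chi$ is given by one of the formulas $0$, $\pm1$, $\pm(\vartheta(u)+\vartheta(u)^{-1})$. Both the class size and the formula depend only on $E$ and $\chi$. By \eqref{eq_weil} the sum is $O(q^{5/2})$, so the eigenvalue is $O(q^{-3/2})$.

\emph{Case 2: $\fp$ is odd and $k\geq2$.} Take $c=0$ and $M=e(k-1)$. Then $\tr(P^M)=\fp^{k-1}$ and $\tr(P^{M+1})=\fp^k$. For $j\geq1$, the classes of $u-1$ modulo $P^{j+1}$, with $u\in G_j$, are exactly the classes of the traceless elements of $P^j$. One inclusion follows from $\tr(u-1)=-\nr(u-1)$. For the other, take $u=(1+Y/2)(1-Y/2)^{-1}$.

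Write $F=\sum_hF_h$, where $F_h$ is the restriction of $F$ to a coset $hG_1$ with $\tr h\notin\fp$. For $u\in G_M$,
\[F_h(xu)=F_h(ux)=\chi_h(u)F_h(x),\;\;\text{where}\;\;\chi_h(u)=\psi\big(\tr(h(u-1))\big).\]
Thus $\chi_h$ is a character of $G_M$. The operator of $F_h$ preserves the $\overline{\chi_h}$-eigenspace for right translation by $G_M$, and it kills the orthogonal complement. The character $\chi_h$ determines the traceless part of $h$ modulo $P$. Since $\nr h=1$, at most two cosets have the same character. Hence $\|F\|\leq2\max_h\|F_h\|$.

The function $\Phi_{F_h}$ is supported on $G_1$, where
\[\Phi_{F_h}(x)=\int_{hG_1}\psi\big(\tr((x^{-1}-1)y)\big)\,dy.\]
Let $x\in G_j\setminus G_{j+1}$ with $1\leq j<M$, and write $x^{-1}-1\equiv Z$ modulo $P^{j+1}$ with $Z$ traceless. Given a traceless $Y\in P^{M-j}$, choose $u\in G_{M-j}$ with $u-1\equiv Y$ modulo $P^{M-j+1}$. The substitution $y\mapsto yu$ multiplies the integral by $\psi(\tr(ZhY))$. We claim that this factor differs from $1$ for some $Y$.

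If $e=2$ and $j$ is odd, every class in $P^{M-j}/P^{M-j+1}$ has a traceless representative. Since $ZhP^{M-j}=P^M$, the claim follows. Otherwise $Z=\pi^{j/e}Z_0$ with $Z_0\notin P$. If the claim failed, $Z_0h$ would be orthogonal to all traceless elements of $\cO/P$, so it would be a non-zero scalar modulo $P$. Then $\tr Z_0=0$ would force $\tr h=\tr h^{-1}\in\fp$, a contradiction.

So $\Phi_{F_h}$ is supported on $G_M$. By \eqref{eq_vol} and \eqref{eq_TT},
\[\|F_h\|^2\leq\vol(G_1)\vol(G_M)\leq4\kappa^2q^{-3k}.\]

\emph{Case 3: $\fp$ divides $2$.} Take $c=0$. It suffices to bound the restriction $F_+$ of $F$ to $H$, since the restriction to $-H$ is a translate of $\overline{F_+}$. Let $x\in H$ and $\delta=x^{-1}-1$. Suppose that $\delta\in\pi^j\cO\setminus\pi^{j+1}\cO$ and $\pi^{k-1-j}\in64\fo$.

The dual of $\cO$ lies in $\pi^{-1}\cO$, so some $z\in\cO$ has $\tr(\delta z)=2\pi^j$. Moreover, $\tr\delta=-\nr\delta\in8\pi^j\fo$. The traceless element $Y=2z-\tr z$ therefore satisfies $\tr(\delta Y)\in4\pi^j\fo^\times$. Choose $b\in\fp^{k-1}$ with $\psi(b)\neq1$, and set
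\[\lambda=\frac b{2\tr(\delta Y)}\in8\fo,\qquad u=(1+\lambda Y)(1-\lambda Y)^{-1}\in H.\]
For all $y\in H$,
\[\tr(\delta y(u-1))=2\lambda\tr\big(\delta yY(1-\lambda Y)^{-1}\big)\equiv b\mod 16\lambda\pi^j\fo,\]
and $16\lambda\pi^j\fo=2b\fo\subset\fp^k$. The substitution $y\mapsto yu$ now shows that $\Phi_{F_+}(x)=0$. So $\Phi_{F_+}$ is supported on $G\cap(1+\frac{\pi^k}{64}\cO)$. This set has volume at most $2|2|^{-18}q^{-3k}$, and \eqref{eq_TT} finishes the proof.
\end{proof}

For multiplicities we need a bound without the weight. It is a form of the familiar eigenvalue bound for incidences between points and hyperplanes.

\begin{lem}\label{lem_inc} Let $t\in\fo$, and let $\gamma\in\cO$ have norm of valuation $0$ or $1$. For $k\geq0$ and $x\in G$, put
\[R_k(x)=\sum_{\psi\text{ of level }k}\psi\big(\tr(\gamma x)-t\big).\]
Then $|R_k|\leq q^k$ and $\|R_k\|\leq4\,|2\nr\gamma|^{-1/2}\,\kappa\,q^{-k/2}$.
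\end{lem}

\begin{proof} The first bound and the case $k=0$ are clear. Let $k\geq1$, fix $\psi$ of level $k$, and put $M=e(k-1)$ and $A=(\fo/\fp^k)^\times$. The group $\mathcal A=\cO/P^{M+1}\oplus\fo/\fp^k$ has order $q^{5k}\kappa^{-2}$. It carries the perfect pairing $\langle(x,a),(y,b)\rangle=\psi(\tr(xy)+ab)$, whose matrix has norm $|\mathcal A|^{1/2}$. The function $R_k$ is defined on $\overline G=G/G_{M+1}$, which has order at least $\frac12q^{3k}\kappa^{-2}$, and
\[R_k(x^{-1}y)=\frac1{|A|}\sum_{a,b\in A}\big\langle(a\gamma x^{-1},a),(by,-bt)\big\rangle.\]
We bound the fibres of the two maps $A\times\overline G\to\mathcal A$ in this formula.

A fibre of $(a,x)\mapsto(a\gamma x^{-1},a)$ has the size of $\{u\in\overline G:\gamma(u-1)\in P^{M+1}\}$. This is $1$ if $\nr\gamma$ is a unit. Otherwise it is $q$ in the split case, as one sees by reducing to $\gamma=\mathrm{diag}(1,\pi)$, and it is $[G_M:G_{M+1}]\leq q+1$ in the ramified case. So these fibres have at most $r_1=2|\nr\gamma|^{-1}$ elements.

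If $by=b'y'$ in $\cO/P^{M+1}$, then taking norms gives $b^2\equiv b'^2$ modulo $\fp^k$. So the fibres of $(b,y)\mapsto(by,-bt)$ have at most $r_2=2|2|^{-1}$ elements.

Pulling a function back from $\overline G$ to $A\times\overline G$ and pushing it forward to $\mathcal A$ multiplies its $\ell^2$-norm by at most $(|A|r_i)^{1/2}$. Hence $\|R_k\|\leq(r_1r_2|\mathcal A|)^{1/2}/|\overline G|$, which is the stated bound.
\end{proof}

We now return to the global notation. Let $F=\bigotimes_{\fp\in\Sigma}F_\fp$ be a function on $G_\Sigma$ and let $h\in G_\Sigma$. Testing the operator of $F$ against the indicator functions of $U_\Sigma h^{-1}$ and $U_\Sigma$ gives
\begin{equation}\label{eq_avg}
\big|\EE_{u\in U_\Sigma}F(hu)\big|\leq\iota\prod_{\fp\in\Sigma}\|F_\fp\|.
\end{equation}
This does not require $U_\Sigma$ to be a product. It remains true if $\Sigma$ is enlarged.

\section{Avoiding trace zero}\label{sec_sieve}

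Write $w_\Sigma=\bigotimes_{\fp\in\Sigma}w_\fp$. The conditions at different primes can be strongly correlated on a subgroup of $G_\Sigma$. Nevertheless, each costs only a bounded factor.

\begin{lem}\label{lem_sieve} Every open subgroup $W\subset G_\Sigma$ satisfies $\EE_W\,w_\Sigma\geq2^{-10n}\,24^{-|\Sigma|}$.
\end{lem}

\begin{proof} At a prime dividing $2$, the group $H$ has index at most $2|2|_\fp^{-9}$. So we lose a factor of at most $2^{10n}$ by passing to the subgroup of $W$ whose dyadic coordinates lie in these groups.

At an odd prime, $G/\pm G_1$ is a subgroup of $\PSL_2(\FF_q)$. An element has trace in $\fp$ if and only if its image is an involution, that is, has order exactly $2$. It therefore suffices to prove the following. \emph{Let $V\subset V_1\times\dots\times V_m$ be a subgroup that surjects onto each factor, where $V_j\subset\PSL_2(\FF_{q_j})$ and $q_j$ is odd. Then a proportion of at least $24^{-m}$ of the elements of $V$ have no involution as a coordinate.}

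We use Dickson's classification \cite[II.8.27]{Hup}. A solvable $V_j$ is dihedral, $A_4$ or $S_4$, or has a normal subgroup of odd order with cyclic quotient. A non-solvable $V_j$ has a non-abelian simple normal subgroup $N_j$ of index at most $2$ with trivial centralizer.

Each solvable $V_j$ has a colouring with at most $24$ colours in which $x^{-1}y$ is never an involution for $x,y$ of the same colour. Indeed, a cyclic group has at most one involution and needs two colours. This colouring pulls back along any map with kernel of odd order. A dihedral group needs four colours, and $A_4$ and $S_4$ have at most $24$ elements. Suppose that $m'$ factors are solvable. By Cauchy--Schwarz, two independent uniform elements $x,y\in V$ have the same colours in all these factors with probability at least $24^{-m'}$. Since $x^{-1}y$ is uniform, at least this proportion of $V$ has no involution in a solvable factor.

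Let $N$ be the last term of the derived series of $V$. It is trivial in the solvable factors and projects onto $N_j$ in the others. By Scott's lemma on subdirect products of non-abelian simple groups \cite{Sco}, the non-solvable indices split into blocks $b$ with $N=\prod_bN^{(b)}$. Here $N^{(b)}$ is the subgroup of $N$ supported on $b$, and it maps isomorphically onto $N_j$ for each $j\in b$. Each $N^{(b)}$ is normal in $V$. For $j\in b$, the order of $x_j$ equals the order of the automorphism that $x$ induces on $N^{(b)}$.

As $x$ runs over a coset of $N$, these automorphisms are independent, and each is uniform in a coset of the inner automorphisms. Suppose that such a coset contains an involution $\alpha$. The composite of $\alpha$ with conjugation by $y$ squares to the identity if and only if $\alpha(y)=y^{-1}$. By a classical result of Miller, an automorphism of a non-abelian finite group inverts at most $3/4$ of its elements. So in each coset of $N$, a proportion of at least $4^{-(m-m')}$ has no involution in a non-solvable factor. The solvable coordinates are constant on these cosets, and the claim follows.
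\end{proof}

\section{From local traces to closed geodesics}\label{sec_global}

Take $\fp_0$ from Lemma \ref{lem_size}(c) and put $\Sigma'=\Sigma\cup\{\fp_0\}$. Let $S_0\subset S$ consist of the classes that are squares at all primes in $\Sigma'$. Then $[S:S_0]\leq2^n4^{|\Sigma'|}\preceq1$.

For $d\in S_0$, choose an id\`ele $a_d$ as follows. At $\Sigma'$ and at the archimedean places it is a square root of $d$. Elsewhere its valuation is half that of $d$. Its id\`ele norm is $1$. By \eqref{eq_adapted}, the element $h_d=(\gamma_d/a_d)_\Sigma$ lies in $G_\Sigma$.

The set $W=\bigcup_{d\in S_0}\{\pm1\}^\Sigma h_dU_\Sigma$ is a group, and $d\mapsto h_d$ induces a homomorphism from $S_0$ onto $W/\{\pm1\}^\Sigma U_\Sigma$. The weight $w_\Sigma$ is even in each coordinate. So Lemmas \ref{lem_size}(a) and \ref{lem_sieve} give
\begin{equation}\label{eq_main}
\sum_{d\in S_0}\EE_{u\in U_\Sigma}w_\Sigma(h_du)=|S_0|\cdot\EE_W\,w_\Sigma\succeq|S|.
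\end{equation}

\begin{prp}\label{prp_realize} Let $d\in S_0$ and $t\in K$. Suppose that the ad\`ele $\tau=t/a_d$ satisfies:
\begin{itemize}
\item[1.] $\tau_\Sigma\in\tr(h_dU_\Sigma)$;
\item[2.] $\tau_\fp\in\fo_\fp$ for all $\fp\notin\Sigma$, and $\tau_{\fp_0}-2$ is a uniformizer;
\item[3.] $|\tau_v|<2$ for all archimedean $v\neq v_0$.
\end{itemize}
Then $\gamma_d\Gamma^1$ contains an element of trace $t$.
\end{prp}

\begin{proof} Let $L=K[x]/(x^2-tx+d)$. This is a field. It is ramified at $\fp_0$ and complex at the archimedean places $v\neq v_0$.

There is an element $y\in\gamma_dU$ of trace $t$. At $\Sigma$ this is the first condition. At the other primes, $(\gamma_d/a_d)G_\fp$ is a coset of $\SL_2(\fo_\fp)$ in $\GL_2(\fo_\fp)$, so it contains a companion matrix of any integral trace. Thus $L$ embeds in $B$ at every place, and therefore globally. We regard $x$ as an element of $B$.

We have $y=bxb^{-1}$ for some $b\in\widehat B^\times$. Here we use that, at almost all primes, $x$ and $y$ are integral with distinct eigenvalues modulo $\fp$, so that they are conjugate under $\GL_2(\fo_\fp)$. View $\nr b$ as an id\`ele with archimedean components $1$.

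By class field theory, $K^\times\Nm_{L/K}(\mathbb A_L^\times)$ has index two in the id\`eles. It does not contain $\fo_{\fp_0}^\times$, because $\fp_0$ ramifies in $L$. Conjugation by $\GL_2(\fo_{\fp_0})$ preserves $\gamma_dU$. After conjugating $y$, we may therefore assume that $\nr b=c\,\Nm_{L/K}(z)$ with $c\in K^\times$ and $z\in\mathbb A_L^\times$.

The number $c$ is positive at all archimedean $v\neq v_0$. By the Hasse--Schilling theorem, $c=\nr\beta$ for some $\beta\in B^\times$. Let $z_f$ be the finite part of $z$. Then $bz_f^{-1}\beta^{-1}\in\widehat B^1$, and by strong approximation it equals $u\beta_1$ with $u\in U$ and $\beta_1\in B^1$. Since $z_f$ commutes with $x$,
\[(\beta_1\beta)x(\beta_1\beta)^{-1}=u^{-1}yu\in B\cap\gamma_dU=\gamma_d\Gamma^1.\qedhere\]
\end{proof}

\section{The systole}\label{sec_sys}

It remains to find a small $t$ to which Proposition \ref{prp_realize} applies.

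\begin{thm}\label{thm_sys} For every $\varepsilon>0$ there is a constant $C_\varepsilon$ with the following property. Let $X$ be a closed orientable congruence arithmetic hyperbolic manifold of dimension $2$ or $3$, with invariant trace field of degree $n$. Then
\[\sys(X)\leq\begin{cases}\big(\frac43+\varepsilon\big)\log g(X)+C_\varepsilon n&\text{if }\dim X=2,\\[2pt] \big(\frac23+\varepsilon\big)\log\vol(X)+C_\varepsilon n&\text{if }\dim X=3.\end{cases}\]
\end{thm}

\begin{proof} Fix $0<\varepsilon\leq1/6$ and put $s=1+\varepsilon$. In this proof $C$ may depend on $\varepsilon$.

\emph{The test function.} For archimedean $v\neq v_0$, let $\varphi_v(x)=\max\{0,1-|x|\}$. At $v_0$, fix a smooth probability density supported on the numbers of modulus between $3$ and $4$. Let $\varphi_{v_0}$ be the probability density obtained by dilating it by a real factor $\rho\geq1$, to be chosen below. Put $T=|\rho|_{v_0}=\rho^{r-1}$. Then
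\begin{equation}\label{eq_decay}
|\widehat\varphi_v(\eta)|\leq C(1+|\eta|_v)^{-2}\;\;(v\neq v_0),\qquad|\widehat\varphi_{v_0}(\eta)|\leq C(1+T|\eta|_{v_0})^{-2}.
\end{equation}

For $d\in S_0$ we define a measure $\nu_d$ on $\prod_{\fp\in\Sigma'}\fo_\fp$. Push the measure $w_\Sigma(h_du)\,du$ forward under $u\mapsto\tr(h_du)$, where $du$ is the probability measure on $U_\Sigma$. Then multiply by the uniform probability measure on $2+\pi_0+\fp_0^2$, where $\pi_0$ is a uniformizer at $\fp_0$.

Let $\fm=\prod_{\fp\in\Sigma'}\fp^j$ with $j\geq2$. Define a non-negative function on the ad\`eles by
\[f_d(\tau)=\prod_{v\mid\infty}\varphi_v(\tau_v)\cdot\Nm\fm\cdot\nu_d(\tau_{\Sigma'}+\fm)\cdot\prod_{\fp\notin\Sigma'}1_{\fo_\fp}(\tau_\fp).\]
We use the standard additive character, the self-dual measures at infinity, and the measures with $\vol(\fo_\fp)=1$. Poisson summation gives
\begin{equation}\label{eq_poisson}
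\sqrt D\sum_{d\in S_0}\sum_{t\in K}f_d(t/a_d)=\sum_{d\in S_0}\widehat f_d(0)+\sum_{d\in S_0}\sum_{\xi\in K^\times}\widehat f_d(a_d\xi).
\end{equation}
This is justified because $f_d$ is continuous with compact support and, as we will see, the right hand side converges absolutely. By \eqref{eq_main}, the first sum on the right is at least $C^{-n}(DI)^{-\varepsilon}|S|$. We bound the second sum independently of $\fm$.

\emph{The finite places.} Let $\mathfrak a_d$ be the fractional ideal of $a_d$ and let $\mathfrak d$ be the different of $K$. For $\xi\neq0$, write
\[\xi\mathfrak a_d\mathfrak d=\mathfrak c\fq^{-1},\]
with $\mathfrak c$ and $\fq$ coprime integral ideals. The finite part of $\widehat f_d(a_d\xi)$ vanishes unless $\fq\mid\fm$. In that case it is the integral against $\nu_d$ of a character of conductor $\fq$. Let $\beta(\fq)$ be the largest modulus of such an integral, over all $d$ and all characters of conductor $\fq$.

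Write $\fq=\fq'\fp_0^i$ with $\fq'$ supported on $\Sigma$. The integral at $\fp_0$ has modulus at most $1$, and it vanishes if $i>2$. At the primes dividing $\fq'$, apply Lemma \ref{lem_osc} and expand the product of the $c_\fp+F_\fp$. The terms correspond to coprime factorizations $\fq'=\fq_1\fq_2$ with $\fq_1$ squarefree, where $\fq_1$ collects the primes at which we take the constant. We bound each term both trivially and by \eqref{eq_avg}. Since $\prod_\fp|2|_\fp^{-1}=2^n$, it has modulus at most
\[\frac{C^{n+|\Sigma|}}{\Nm\fq_1}\min\Big\{1,\frac I{\Nm\fq_2^{3/2}}\Big\}\leq\frac{C^{n+|\Sigma|}\,I^{2/3+2\varepsilon}}{\Nm\fq_1\cdot\Nm\fq_2^{1+3\varepsilon}}.\]
Now $\sum_{\fq_1}\Nm\fq_1^\varepsilon\leq2^{|\Sigma|}(6^nI^4)^\varepsilon$ and $\sum_{\fq_2}\Nm\fq_2^{-2\varepsilon}\leq C^{|\Sigma|}$. Using Lemma \ref{lem_size}(a) and (c), we obtain
\begin{equation}\label{eq_beta}
\sum_\fq\Nm\fq^s\beta(\fq)\leq C^n(DI)^{7\varepsilon}I^{2/3}.
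\end{equation}

\emph{The archimedean places.} Fix $\mathfrak c$ and $\fq$, and consider all pairs $(d,\xi)$ that give these ideals. The number $\alpha=d\xi^2$ determines $d$ and $\pm\xi$. It generates the ideal $(\mathfrak c\fq^{-1}\mathfrak d^{-1})^2$, so it lies in a fixed coset of $\fo^\times$. Put $y_v=|\alpha|_v^{1/2}$ for $v\neq v_0$, and $y_{v_0}=T|\alpha|_{v_0}^{1/2}$. Then
\[\prod_{v\mid\infty}y_v=\frac{T\,\Nm\mathfrak c}{D\,\Nm\fq}.\]

At most $C^n$ of the $\alpha$ have $(\log y_v)_v$ in a given unit cube. Indeed, their ratios to a fixed one are algebraic integers with bounded conjugates, and distinct algebraic integers differ by at least $1$ in some embedding. Moreover, $(1+y)^{-2}\leq y^{-s}\exp(-\frac12|\log y|)$ for all $y>0$. Summing over unit cubes and using \eqref{eq_decay}, we see that the pairs under consideration contribute at most
\[C^n\Big(\frac{D\,\Nm\fq}{T\,\Nm\mathfrak c}\Big)^s\beta(\fq).\]

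\emph{Conclusion.} We have $\sum_{\mathfrak c}\Nm\mathfrak c^{-s}\leq\zeta(s)^n$ and $T\geq1$. So by \eqref{eq_beta}, the last sum in \eqref{eq_poisson} is at most $C^n(DI)^{8\varepsilon}DI^{2/3}/T$ in absolute value. Hence \eqref{eq_poisson} is positive for every $\fm$ if we choose
\[T=\max\Big\{1,\;C_1^n(DI)^{9\varepsilon}\,\frac{DI^{2/3}}{|S|}\Big\},\]
with $C_1$ large enough in terms of $\varepsilon$. By Lemma \ref{lem_size}(b),
\begin{equation}\label{eq_twothirds}
\frac{DI^{2/3}}{|S|}\leq\Big(\frac{D^{3/2}I}{|S|}\Big)^{2/3}\preceq\vol(X)^{2/3},
\end{equation}
and therefore $T\leq C^n\vol(X)^{2/3+30\varepsilon}$.

For each $\fm$ we now have a pair $(d,t)$ with $f_d(t/a_d)>0$. These pairs lie in a finite set, because $t\in\mathfrak a_d$ has bounded conjugates. So one pair occurs for infinitely many $\fm$. Since $\tr(h_dU_\Sigma)$ is closed, this pair satisfies the conditions of Proposition \ref{prp_realize}.

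It follows that $\Gamma$ has an element whose lift to $\SL_2(K_{v_0})$ has trace of modulus between $3\rho$ and $4\rho$. Its larger eigenvalue has modulus in $(1,5\rho]$. So $X$ has a closed geodesic of length at most
\[2\log(5\rho)=\frac2{r-1}\log T+2\log5.\]
For a surface, $\vol(X)=4\pi(g-1)$. Rescaling $\varepsilon$ gives the theorem.
\end{proof}

\section{The kissing number}\label{sec_kiss}

From now on $X$ is a surface. We bound the multiplicity of every length.

\begin{thm}\label{thm_kiss} For every $\varepsilon>0$ there is a constant $C_\varepsilon$ with the following property. Let $X$ be a closed orientable congruence surface of genus $g$, with invariant trace field of degree $n$. Then for every $\ell>0$, the number of primitive closed geodesics of length $\ell$ on $X$ is at most
\[C_\varepsilon^n\big(g^{2/3}e^{\ell/2}\big)^{1+\varepsilon}.\]
Moreover, $\Kiss(X)\leq C_\varepsilon^n\,g^{4/3+\varepsilon}$.
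\end{thm}

\begin{proof} The second claim follows from the first and Theorem \ref{thm_sys}. We may assume that $\varepsilon\leq1/3$, and we again let $C$ depend on $\varepsilon$.

\emph{Reduction to one trace.} Suppose that $\gamma\in\gamma_d\Gamma^1$ has translation length $\ell$ and trace $t$. Put
\[\theta=t^2/d-4=\tr(\gamma^2/d)-2\in\fo.\]
This equals $4\sinh^2(\ell/2)$ at $v_0$ and lies in $[-4,0]$ at the other archimedean places. So $|\Nm\theta|\leq4^ne^\ell$. The length $\ell$ determines $\theta$. As $t\neq0$, it also determines $d\in S$ and $\pm t$.

Let $Y$ be the variety of quaternions with trace $t$ and norm $d$, and let $\mathcal N$ be the number of $\Gamma^1$-conjugacy classes in $Y(K)\cap\gamma_d\Gamma^1$. Since $-1\in\Gamma^1$, each element of $\Gamma$ of length $\ell$ is represented in this set. A primitive element generates its own centralizer, and $S$ has exponent at most two. So a primitive conjugacy class of $\Gamma$ splits into at least $|S|/2$ classes under $\Gamma^1$. The number we want to bound is thus at most $2\mathcal N/|S|$.

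\emph{Counting classes.} Let $L=K(\gamma)$, let $J=\prod J_\fp$ be the maximal compact subgroup of $\widehat L^1$, and put $h^1=[\widehat L^1:L^1J]$. The group $\widehat L^1/L^1J$ maps to the class group of $L$. Its kernel embeds in $\fo^\times/\Nm_{L/K}\fo_L^\times$, by taking the norm of a generator. Hence $h^1\leq2^nh_L$.

Normalize Haar measures on $B^1_\fp$ and $L^1_\fp$ so that $G_\fp$ and $J_\fp$ have volume one. Let $m_\fp$ be the measure on $Y(K_\fp)$ that is the quotient measure on each $B^1_\fp$-orbit, and let $m=\prod m_\fp$.

Fix $x\in Y(K)\cap\gamma_dU$ and identify $L$ with $K(x)$. Suppose that $x'=uxu^{-1}\in Y(K)$ with $u\in U$. Then $x'=\beta x\beta^{-1}$ for some $\beta\in B^\times$, and $\nr\beta$ is a local norm from $L$ at every place. By Hasse's norm theorem, we may take $\beta\in B^1$. The class of $\beta^{-1}u$ in $\widehat L^1/L^1(\widehat L^1\cap U)$ determines the $\Gamma^1$-class of $x'$. So the $U$-orbit of $x$ contains at most $h^1[J:\widehat L^1\cap U]$ such classes. This orbit has measure $\iota^{-1}[J:\widehat L^1\cap U]$. Summing over orbits,
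\begin{equation}\label{eq_count}
\mathcal N\leq2^nh_L\cdot\iota\cdot m(\widehat Y\cap\gamma_dU).
\end{equation}

Let $\Sigma_\theta$ consist of $\Sigma$ and the primes dividing $\theta$. Outside $\Sigma_\theta$, the extension $L/K$ is unramified and $Y(K_\fp)\cap\gamma_dG_\fp$ is a single $G_\fp$-orbit of measure $1$.

\emph{Comparing measures.} Disintegrate the Haar measure on $\gamma_dB^1_\fp$ along the trace, with respect to the measure $|d|_\fp^{-1/2}dt$ on $K_\fp$. Let $\mu_\fp$ be the resulting measure on $Y(K_\fp)$. Let $j_\fp$ be the volume of $J_\fp$ for the measure $|dz/z|$.

For $x\in Y(K_\fp)$, the map $(b,z)\mapsto bxzb^{-1}$ on $B^1_\fp/L^1_\fp\times L_\fp^1$ has Jacobian
\[|(1-x/\bar x)(1-\bar x/x)|_\fp=|\theta|_\fp\]
at $z=1$, as in Weyl's integration formula. The differential of $\tr(xz)$ there is $(x-\bar x)\,dz/z$, and $(x-\bar x)^2=d\theta$. Therefore
\[m_\fp=|\theta|_\fp^{-1/2}\,j_\fp\,\mu_\fp.\]
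The measure $|dz\,d\bar z/z\bar z|$ gives the units of $L_\fp$ volume at most $|\mathrm{disc}(L/K)|_\fp^{1/2}$. Their norms form a subgroup of index at most two in $\fo_\fp^\times$, of volume at least $1/4$. So $j_\fp\leq4|\mathrm{disc}(L/K)|_\fp^{1/2}$. With $\Delta=\Nm\,\mathrm{disc}(L/K)$, we obtain
\begin{equation}\label{eq_compare}
\iota\cdot m(\widehat Y\cap\gamma_dU)\leq4^{|\Sigma_\theta|}\,|\Nm\theta|^{1/2}\Delta^{-1/2}\,\sigma.
\end{equation}
Here $\sigma$ is the density at $t$ of $\tr(\gamma_du)$, for uniform $u\in U_{\Sigma_\theta}$, with respect to $\prod_{\fp\in\Sigma_\theta}|d|_\fp^{-1/2}dt$.

\emph{The density.} By \eqref{eq_adapted}, at each $\fp\in\Sigma_\theta$ we can multiply $\gamma_d$ by a scalar to get an element $\gamma_\fp\in\cO_\fp$ whose norm has valuation $0$ or $1$. We multiply $t$ by the same scalar. The result is integral, since its square is $(\theta+4)\nr\gamma_\fp$. Let $R_{\fp,k}$ be the corresponding functions from Lemma \ref{lem_inc}. The rescaling does not change $\sigma$, so Fourier expansion gives
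\[\sigma=\prod_{\fp\in\Sigma_\theta}|\nr\gamma_\fp|_\fp^{1/2}\cdot\sum_\fq\EE_{u\in U_{\Sigma_\theta}}\prod_{\fp\in\Sigma_\theta}R_{\fp,k_\fp}(u_\fp),\]
where $\fq=\prod\fp^{k_\fp}$ runs over the ideals supported on $\Sigma_\theta$. By Lemma \ref{lem_inc} and \eqref{eq_avg}, the contribution of $\fq$ has modulus at most
\[C^{n+|\Sigma_\theta|}\min\big\{\Nm\fq,\;I\,\Nm\fq^{-1/2}\big\}\leq C^{n+|\Sigma_\theta|}\,I^{2/3+\varepsilon}\,\Nm\fq^{-3\varepsilon/2}.\]
Summing over $\fq$ gives $\sigma\leq C^{n+|\Sigma_\theta|}I^{2/3+\varepsilon}$.

Finally, $L$ has absolute discriminant $D^2\Delta$. So \eqref{eq_class} gives $h_L\leq C^n(D\Delta^{1/2})^{1+\varepsilon}$. Combining this with \eqref{eq_count} and \eqref{eq_compare},
\[\frac{\mathcal N}{|S|}\leq C^{n+|\Sigma_\theta|}\,(DI\Delta)^\varepsilon\cdot\frac{DI^{2/3}}{|S|}\cdot|\Nm\theta|^{1/2}.\]
The discriminant of a quadratic extension of $K_\fp$ divides $4\fp$, so
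\[\Delta\leq4^n\prod_{\fp\in\Sigma_\theta}q_\fp\leq24^nI^4|\Nm\theta|.\]
As in Lemma \ref{lem_size}(a), this bound on the product also gives $C^{|\Sigma_\theta|}\leq C_2^n(I|\Nm\theta|)^\varepsilon$, with $C_2$ depending only on $\varepsilon$. The theorem now follows from \eqref{eq_twothirds}, Lemma \ref{lem_size}(b) and $|\Nm\theta|\leq4^ne^\ell$, after rescaling $\varepsilon$.
\end{proof}

\begin{cor}\label{cor_fields} Let $X_k$ be closed congruence surfaces of genus $g_k\to\infty$, with invariant trace fields of degree $n_k$ and absolute discriminant $D_k$. Suppose that there is a $\delta>0$ such that, for each $k$,
\[\sys(X_k)\geq\Big(\frac43+\delta\Big)\log g_k\;\;\text{or}\;\;\Kiss(X_k)\geq g_k^{4/3+\delta}.\]
Then $n_k\to\infty$, and $D_k^{1/n_k}$ is bounded in terms of $\delta$.
\end{cor}

\begin{proof} The two theorems with $\varepsilon=\delta/2$ give $\log g_k\leq C_\delta n_k$. By Lemma \ref{lem_size}(b), $D_k\leq C^{n_k}g_k^3$.
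\end{proof}

The degree enters our estimates through a bounded loss at each archimedean place and at each prime of small norm. Over fields of bounded root discriminant, these losses can add up to a power of the genus. Our argument does not determine the growth of systoles or kissing numbers in that range.

\end{document}
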